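# Hilbert's Tenth Problem is undecidable over every function field of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finitely generated extension of an arbitrary field $k_0$ of characteristic $p>0$, and let $t\in K$ be transcendental over $k_0$. We prove that $\mathbb F_p[t]$ is Diophantine in $K$, and in every ring between $\mathbb F_p[t]$ and $K$. Hence Hilbert's Tenth Problem with coefficients in $\mathbb F_p[t]$ is undecidable over all these rings. This includes the open case $\overline{\mathbb F}_p(t)$. We also determine the Diophantine sets of every infinite finitely generated field or domain of characteristic $p$, and of every function field over $\overline{\mathbb F}_p$.

## 1. Introduction

A *function field* over $k_0$ is a finitely generated transcendental extension of $k_0$. All fields have characteristic $p>0$. A subset of $R^m$ is *Diophantine* over a ring $R$ if it is a projection of the solution set of a finite system of polynomial equations over $R$. *Listable* means recursively enumerable.

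### 1.1. Previously known results

Pheidas [Phe] and Videla [Vid] proved that Hilbert's Tenth Problem over $\mathbb F_q(t)$ is undecidable. Kim and Roush [KR] and Shlapentokh [Sh1, Sh2] treated more general function fields of odd characteristic. Eisenträger [Ei1] proved undecidability for one-variable function fields $K$ of characteristic $2$ under two hypotheses: the algebraic closure $C$ of $\mathbb F_2$ in $K$ has a quadratic extension, and $K$ is a constant extension of a function field over $C$.

The strongest undecidability results that I know of cover function fields over $k_0$ in the following cases.

* $k_0$ does not contain $\overline{\mathbb F}_p$ (Eisenträger–Shlapentokh [ES]). Daans [Daa] showed that coefficients in $\mathbb F_p[t]$ suffice, for any $t$ transcendental over $k_0$.
* $k_0$ is algebraically closed, $p$ is odd, and the transcendence degree is at least $2$ (Eisenträger [Ei2]).
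* The transcendence degree is $1$, $k_0$ is large, and $k_0(\sqrt{-1})$ has a separable extension of even degree (Becher–Daans–Dittmann [BDD]).

Curves over algebraically closed fields are not covered. This case is called "the big open question" in [ES], and the case $\overline{\mathbb F}_p(t)$ is posed again in [Daa].

On the classification of Diophantine sets, Demeyer proved the following.

**Theorem D** ([Dem]). *Let $t$ be a single variable. Every listable subset of $\mathbb F_p[t]^m$ is Diophantine over $\mathbb F_p[t]$.*

In November 2026, Pasten and Vidaux [PV] proved three results for $q\equiv3\pmod 4$. The ring $\mathbb F_q[t]$ is Diophantine in $\mathbb F_q(t)$. The field $\mathbb F_q(t)$ is Diophantine in each finite separable extension with constant field $\mathbb F_q$. Over such an extension, listable sets are Diophantine. They ask whether similar results hold over $\overline{\mathbb F}_p$.

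They also report that Fehm independently obtained the first result without the congruence condition, along with further results on $\mathbb F_q(t)$. I rely on their description of that work, and have not been able to consult the related preprint [Ex].

### 1.2. New results

Throughout, $K$ is a function field over an arbitrary field $k_0$, and $t=(t_1,\dots,t_d)$, with $d\ge1$, is a tuple in $K$ that is algebraically independent over $k_0$. We do not assume that $t$ is a transcendence basis, and we make no separability assumption. Put
$$A=\mathbb F_p[t_1,\dots,t_d].$$

Call $X\subseteq A^m$ *strongly Diophantine* for $(A,K)$ if there is a finite system $S(x,y)$ of polynomial equations with coefficients in $A$ such that:

* every solution $(x,y)$ with coordinates in $K$ has $x\in X$;
* every $x\in X$ extends to a solution $(x,y)$ with coordinates in $A$.

Such a system defines $X$ in every ring $R$ with $A\subseteq R\subseteq K$. We call the values of $y$ *witnesses*.

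**Theorem 1.** *Every listable subset of $A^m$, and in particular $A$ itself, is strongly Diophantine for $(A,K)$.*

**Theorem 2.** *Let $K$ be any function field over any field $k_0$ of characteristic $p>0$, and let $t\in K$ be transcendental over $k_0$. Let $R$ be any subring of $K$ containing $t$, for example $K$ itself. No algorithm decides whether a multivariate polynomial with coefficients in $\mathbb F_p[t]$ has a zero in $R$.*

Theorem 2 removes all hypotheses on the constant field, the transcendence degree and the prime $p$ from the undecidability theorems above. A transcendental coefficient is needed in general: an equation over $\mathbb F_p$ is solvable in $\overline{\mathbb F}_p(t)$ exactly when it is solvable in $\overline{\mathbb F}_p$, and this is decidable.

**Theorem 3.** *Let $R$ be an infinite finitely generated field, or an infinite finitely generated integral domain, of characteristic $p$. A subset of $R^m$ is Diophantine over $R$ if and only if it is listable.*

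This extends the classification in [PV] to all global function fields, and to every transcendence degree.

**Theorem 4.** *Let $K$ be a function field over $\Omega=\overline{\mathbb F}_p$, with a fixed computable presentation. A set $X\subseteq K^m$ is Diophantine over $K$ if and only if it is listable and stable under $\operatorname{Gal}(K/K_0)$ for some finitely generated subfield $K_0$ with $K=\Omega K_0$.*

*In particular, all finitely generated $\Omega$-subalgebras of $K$ and all subfields containing $\Omega$ are Diophantine. If $K$ has transcendence degree $1$, so are all its valuation rings.*

This answers the question of Pasten and Vidaux.

### 1.3. The idea

Let $k$ be algebraically closed, let $t$ be one variable, and let $b\ge4$ be a power of $p$. For $T\in k[t]$, consider the equation
$$g_0^b+tg_1^b+t^2g_2^b=g_0+Tg_1+T^2g_2$$
over $k(t)$. Suppose the largest pole order of the $g_r$ at some finite point is $m\geq1$. Then the left side has a pole of order at least $bm-2>m$, which is impossible. So all solutions are polynomials.

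Now take $T=t^{b^a}$. Passing from the left side to the right side rotates the base-$b$ digits of each exponent, so every cyclic word of length $a+1$ in the digits $0,1,2$ gives a solution. Using the digit $2$ as a marker and letting $a$ vary, we obtain as $g_2$ every polynomial over $\mathbb F_p$ whose exponents have only the digits $0$ and $1$. A second equation of the same kind adds blocks of digits together, and so produces all polynomials. The main technical step, Proposition 3.2, controls the solutions of these equations in a finite extension of $k(t)$ when $b$ is large.

Several ingredients have precedents. Voloch [Vol] used orbits of exponents to construct many polynomial points on curves that change genus. The section operators of §3, and the use of a finite-dimensional space containing their values, are familiar from Christol's theorem [Chr]. Lemma 2.1 uses the Artin–Schreier equations of [Phe] and a Riemann–Hurwitz count as in [Pas, Daa]. Apart from the control of witnesses, that lemma follows from [ES, Daa]. The codings in §6 are in the spirit of [Dem], which also treats the ring $\overline{\mathbb F}_p[t]$.

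Beyond textbook facts, the only external result we use is Theorem D.

### 1.4. Notation

We write $\mathbb N=\{0,1,\dots\}$ and $[q]=\{0,\dots,q-1\}^d$. For $j\in\mathbb N^d$ and an integer $n\geq1$, put
$$t^j=t_1^{j_1}\cdots t_d^{j_d},\qquad t^{(n)}=(t_1^n,\dots,t_d^n),\qquad \theta=t_1\cdots t_d.$$
Thus $T^j=t^{nj}$ when $T=t^{(n)}$. The symbol $\deg$ denotes total degree. For a field $F$ and a power $q$ of $p$, the subfield of $q$-th powers is $F^q$.

Strongly Diophantine sets are closed under finite products, intersections and unions, and under images by polynomial maps over $A$. For unions, multiply the equations of the two systems in pairs.

## 2. Frobenius powers

**Lemma 2.1.** *Let $x\in K$ be transcendental over $k_0$. For every sufficiently large power $b$ of $p$, the set $\{x^{b^a}:a\ge0\}$ is strongly Diophantine for $(\mathbb F_p[x],K)$.*

*Proof.* Choose $\mu\in\{5,6\}$ prime to $p$ and put $\varphi(X)=X^\mu-1$. Consider the following system in $T,u,w$:
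$$
\begin{aligned}
T-x&=u^b-u,\\
\varphi(T)^{b-1}\varphi(x)-\varphi(T)^b&=\varphi(x)\bigl(w^b-w\varphi(T)^{b-1}\bigr).
\end{aligned}\tag{1}
$$
When $\varphi(T)\ne0$, the second equation says
$$\frac1{\varphi(T)}-\frac1{\varphi(x)}=\Bigl(\frac w{\varphi(T)}\Bigr)^b-\frac w{\varphi(T)}.$$
So $T=x^{b^a}$ has the witnesses $u=\sum_{i<a}x^{b^i}$ and $w=\sum_{i<a}\varphi(x)^{b^a-b^i}$, both in $\mathbb F_p[x]$.

For the converse, extend $x$ to a transcendence basis $(x,z)$ of $K/k_0$. Then $K'=K\cdot\overline{k_0(z)}$ is a one-variable function field over an algebraically closed field, and $x$ is nonconstant in it. Let $\gamma$ be its genus, and let $h(y)$ be the degree of the pole divisor of $y$. Assume
$$b=p^\varepsilon>(13h(x)+4\gamma)^2.$$

Write $y\sim y'$ if $y-y'=v^b-v$ for some $v\in K'$. This equivalence relation is preserved by taking $p$-th powers, and $y^b\sim y$. Since $h(v^b-v)=b\,h(v)$, we have
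$$y\sim y'\ \text{ and }\ h(y)+h(y')<b\quad\Longrightarrow\quad y-y'\text{ is constant}.\tag{2}$$

Suppose (1) holds in $K$. By (2), $T$ is nonconstant. Write $T=T_0^{b^a}$ with $T_0\in K'\setminus K'^b$. Then $T_0\sim x$ and $1/\varphi(T_0)\sim1/\varphi(x)$. We must show that $T_0=x$. Write $T_0=S^{p^i}$ and $x=\xi^{p^e}$, where $S,\xi\in K'\setminus K'^p$ and $0\le i,e<\varepsilon$.

Let $\mathfrak p$ be a zero of $\varphi(S)$ that is not a zero of $\varphi(x)$. There $1/\varphi(T_0)-1/\varphi(x)$ has a pole of order $p^i\operatorname{ord}_{\mathfrak p}\varphi(S)$, and this order must be divisible by $b$. Hence $\operatorname{ord}_{\mathfrak p}\varphi(S)\ge2$. It follows that $\varphi(S)$ has at most $\mu h(x)+\mu h(S)/2$ distinct zeros.

The map defined by $S$ is separable. By Riemann–Hurwitz, $\varphi(S)$ therefore has at least $(\mu-2)h(S)-2\gamma+2$ distinct zeros. Comparing the two bounds gives
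$$h(S)\le12h(x)+4\gamma.$$

Choose $\delta\equiv i-e\pmod\varepsilon$ with $|\delta|\le\varepsilon/2$. From $S^{p^i}\sim\xi^{p^e}$ we obtain $S^{p^\delta}\sim\xi$ if $\delta\ge0$, and $S\sim\xi^{p^{-\delta}}$ if $\delta<0$. In either case the heights of the two sides sum to at most $\sqrt b\,(13h(x)+4\gamma)<b$. By (2), the two sides differ by a constant. Constants are $p$-th powers, while $S$ and $\xi$ are not, so $\delta=0$. Hence $i=e$ and $T_0=x+c$ for a constant $c$.

By (2) again, $1/\varphi(x+c)-1/\varphi(x)$ is constant. It vanishes at the poles of $x$, so it is zero. Thus $(x+c)^\mu=x^\mu$, which gives $\mu c=0$ and $c=0$. ∎

**Lemma 2.2.** *For every power $b>1$ of $p$, the set $\mathcal T_b=\{t^{(b^a)}:a\ge1\}$ is strongly Diophantine for $(A,K)$.*

*Proof.* Choose $m$ so large that Lemma 2.1 applies, with base $b^m$, to each of $t_1,\dots,t_d,\theta$. Require that $T_i\in\{t_i^{b^{ma}}:a\ge0\}$ for each $i$, and that $T_1\cdots T_d\in\{\theta^{b^{ma}}:a\ge0\}$. Algebraic independence forces all the exponents to agree. So $\{t^{(b^{ma})}:a\ge0\}$ is strongly Diophantine. The set $\mathcal T_b$ is the union of its images under the coordinatewise $b^e$-th power maps, for $1\le e\le m$. ∎

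## 3. A rigidity theorem

In this section $k$ is algebraically closed, $L=k(t_1,\dots,t_d)$ is a rational function field, and $F/L$ is a finite Galois extension of degree $N$, with trace $\operatorname{Tr}$.

### 3.1. Section operators

Let $q$ be a power of $p$. Separability gives $F=F^qL$ and $[F:F^q]=q^d$. So each $f\in F$ has a unique expression
$$f=\sum_{j\in[q]}t^j(\Lambda_{q,j}f)^q,\qquad \Lambda_{q,j}f\in F.$$
The operators $\Lambda_{q,j}$ are additive. By uniqueness they commute with $\operatorname{Gal}(F/L)$, and hence with $\operatorname{Tr}$. They satisfy
$$\Lambda_{q,j}(y^qf)=y\,\Lambda_{q,j}f,\qquad \Lambda_{q',j'}\Lambda_{q,j}=\Lambda_{qq',\,j+qj'}.\tag{3}$$
They preserve $k[t]$, and $\deg\Lambda_{q,j}f\le(\deg f)/q$ for $f\in k[t]$.

We use the following discrete valuations $v$ of $L$: the *finite* valuations $v_\pi$, for irreducible $\pi\in k[t]$, and the valuation $v_\infty=-\deg$. For $f\in F$, put
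$$\rho_v(f)=\max_w\,(-w(f)),$$
where $w$ runs over the $\mathbb Q$-valued extensions of $v$ to $F$. Thus $\rho_v(0)=-\infty$, and
$$\rho_v(f+g)\le\max(\rho_v(f),\rho_v(g)),\qquad \rho_v(fg)\le\rho_v(f)+\rho_v(g),$$
$$\rho_v(f^q)=q\rho_v(f),\qquad \rho_v(\operatorname{Tr}f)\le\rho_v(f).$$
A positive value of $\rho_v$ is at least $1/N$. For fixed $f$, only finitely many $\rho_v(f)$ are positive.

Call $f$ *integral* if $\rho_v(f)\le0$ for all finite $v$. The integral elements of $L$ are exactly the polynomials.

Fix a basis $y_1,\dots,y_N$ of $F/L$ consisting of integral elements, and let $y_1^*,\dots,y_N^*$ be the dual basis for the trace form. Fix an integer $c\ge0$ that is an upper bound for all $\rho_v(y_l)$ and $\rho_v(y_l^*)$. Since $z=\sum_ly_l^*\operatorname{Tr}(y_lz)$ for $z\in F$, (3) gives
$$\Lambda_{q,j}f=\sum_{l=1}^Ny_l^*\,\Lambda_{q,j}\operatorname{Tr}(y_l^qf).\tag{4}$$

**Lemma 3.1.** *Put $C=2c+1$. For all $q,j,v$ and all $f\in F$,*
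$$\rho_v(\Lambda_{q,j}f)\le\rho_v(f)/q+C.$$

*Proof.* First let $0\ne f\in L$. Write $f=h/g^q$ with $g,h\in k[t]$. Then $\Lambda_{q,j}f=(\Lambda_{q,j}h)/g$, so $\rho_\infty(\Lambda_{q,j}f)\le\rho_\infty(f)/q$.

For $v=v_\pi$, put $m=\lceil\rho_v(f)/q\rceil$ and write $\pi^{qm}f=h/g^q$ with $g,h\in k[t]$ and $\pi\nmid g$. Then $\rho_v(\Lambda_{q,j}f)\le m\le\rho_v(f)/q+1$.

For general $f\in F$, apply these estimates to the traces in (4). This gives the bound $c+(qc+\rho_v(f))/q+1$. ∎

### 3.2. Rigidity

Fix an integer $M\ge1$ and put $D=\{0,\dots,M\}^d$. For powers $q>M$ of $p$, define
$$V_q=\sum_{r\in D}t^rF^q=\{f\in F:\Lambda_{q,j}f=0\text{ for all }j\in[q]\setminus D\}.$$
These are $k$-subspaces of $F$, and they decrease as $q$ increases.

**Proposition 3.2.** *There is a number $b_0>M$, depending only on $F/L$, $t$ and $M$, with the following property. Let $b\ge b_0$ be a power of $p$, let $n=b^a$ with $a\ge1$, and let $E\subseteq D$. Define an additive operator on $F$ by*
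$$\Gamma f=\sum_{r\in E}t^{nr}\Lambda_{b,r}f.$$
*Then the following hold for every $f\in V_b$.*

*(i) If $f-\Gamma f\in k[t]$, then $f$ and all $\Lambda_{b,r}f$ are integral.*

*(ii) If $f=\Gamma f$, then $f\in k[t]$, and $\Lambda_{b,r}f=0$ for all $r\in[b]\setminus E$.*

*Proof.* **Step 0: choice of $b_0$.** Fix a power $q_0>M$ of $p$, and put
$$W=\Bigl\{\sum_l h_ly_l^*:\ h_l\in k[t],\ \deg h_l\le c+dM+1\Bigr\}.$$
This is a finite-dimensional $k$-space. So the decreasing chain $W\cap V_q$ is constant from some power $q_1\ge q_0$ onwards. We claim that
$$W\cap V_{q_1}\subseteq k[t].\tag{5}$$
Indeed, an element $w$ of the left side lies in every $V_q$. It has a unique expression $w=\sum_{r\in D}t^ra_r$ with $a_r\in F^{q_0}$. By uniqueness, each $a_r$ lies in $\bigcap_qF^q$. This intersection is $k$, because $F$ is finitely generated over the algebraically closed field $k$. This proves (5).

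The space $W'=\sum_{i\in[q_1]}\Lambda_{q_1,i}W$ is also finite-dimensional, since the operators are semilinear over the perfect field $k$. Choose $0\ne\eta\in k[t]$ and an integer $\Delta\ge1$ such that the coordinates of every element of $\eta W'$ in the basis $(y_l)$ are polynomials of degree less than $\Delta$. Comparing monomials in each coordinate shows that, for integers $e\ge\Delta$ and finite sums,
$$\sum_{j\in\mathbb N^d}t^{ej}w'_j=0\ \text{ with all }w'_j\in W'\quad\Longrightarrow\quad\text{all }w'_j=0.\tag{6}$$
Set
$$b_0=\max\{q_1\Delta,\ Nq_0C+2,\ dM+q_0C+1\}.$$
None of these choices depends on $b$, $n$, $E$ or $f$.

**Step 1: no finite poles.** We may assume $f\ne0$. For $r\in D$ put $g_r=\Lambda_{b,r}f$, and let $m_v=\max_{r\in D}\rho_v(g_r)$. Since $f\in V_b$,
$$f=\sum_{r\in D}t^r\bigl(g_r^{b/q_0}\bigr)^{q_0}.$$
As $D\subseteq[q_0]$, this says that $\Lambda_{q_0,r}f=g_r^{b/q_0}$. Lemma 3.1 now gives
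$$b\,m_v\le\rho_v(f)+q_0C\qquad\text{for every }v.\tag{7}$$

Suppose that $f-\Gamma f\in k[t]$, that $v$ is finite, and that $m_v>0$. Then $\rho_v(f)\le m_v$. By (7),
$$(b-1)/N\le(b-1)m_v\le q_0C,$$
contrary to $b\geq b_0$. So all $g_r$ are integral, and therefore $f$ is integral. This proves (i).

From now on assume $f=\Gamma f$.

**Step 2: a degree bound.** We have $\rho_\infty(f)\le m_\infty+dMn$. With (7), this gives
$$(b-1)m_\infty\le dMn+q_0C\le(b-1)n.$$
Therefore
$$\rho_\infty(f)\le(dM+1)n.\tag{8}$$
By (i) and (8), each $\operatorname{Tr}(y_l^nf)$ is a polynomial of degree at most $(c+dM+1)n$. Formula (4) then shows that
$$\Lambda_{n,j}f\in W\qquad\text{for all }j\in[n].\tag{9}$$

**Step 3: iteration.** Let $E_i=\{\sum_{l<i}b^lr_l:r_l\in E\}$, with $E_0=\{0\}$. We claim that for $0\le i\le a+1$,
$$f=\sum_{j\in E_i}t^{\,b^{a+1-i}j}\,\Lambda_{b^i,j}f.\tag{10}$$
This is trivial for $i=0$. For $i\le a$, (3) gives
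$$\Gamma\bigl(t^{\,b^{a+1-i}j}\Lambda_{b^i,j}f\bigr)=\sum_{r\in E}t^{\,b^{a-i}(j+b^ir)}\Lambda_{b^{i+1},\,j+b^ir}f.$$
So applying $\Gamma$ to (10) for $i$ yields (10) for $i+1$.

**Step 4: $f$ is a polynomial.** Take $i=a$ in (10). By (9),
$$f=\sum_{j\in E_a}t^{bj}w_j\qquad\text{with }w_j\in W.$$
Let $s\in[q_1]\setminus D$. Since $f\in V_b\subseteq V_{q_1}$,
$$0=\Lambda_{q_1,s}f=\sum_{j\in E_a}t^{(b/q_1)j}\Lambda_{q_1,s}w_j.$$
As $b/q_1\ge\Delta$, (6) gives $\Lambda_{q_1,s}w_j=0$ for every $j$. Hence $w_j\in W\cap V_{q_1}$. By (5), each $w_j$ is a polynomial, and so $f\in k[t]$.

**Step 5: the digits of $f$.** By (8), $\deg f<bn$. So every $\Lambda_{bn,j}f$ is a constant. Taking $i=a+1$ in (10) shows that $f$ is a $k$-linear combination of the monomials $t^j$ with $j\in E_{a+1}$. Each such $j$ is congruent modulo $b$ to an element of $E$. Hence $\Lambda_{b,r}f=0$ for $r\notin E$. ∎

## 4. A Diophantine set between $A$ and $k[t]$

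Return to the field $K$. Extend $t$ to a transcendence basis $(t,z)$ of $K/k_0$. Let $k$ be the algebraic closure of $k_0(z)$ inside an algebraic closure of $K$. Then $t$ is algebraically independent over $k$, and $Kk$ is finite over $L=k(t)$.

Let $F$ be the Galois closure of the maximal separable subextension of $Kk/L$. There is a power $P$ of $p$ with $K^P\subseteq F$. Apply Proposition 3.2 with $M=3P$, and fix a power $b\ge b_0$ of $p$.

In §§4–5, $\mathbb F$ denotes an arbitrary finite subfield of $K$. A *condition* is an existentially quantified finite system of polynomial equations with coefficients in $A$.

**Proposition 4.1.** *There is a condition $\Pi(x)$ such that:*

*(i) if $\Pi(x)$ holds in $K$, then $x\in k[t]$;*

*(ii) for every $\mathbb F$ and every $x\in\mathbb F[t]$, the condition $\Pi(x)$ holds with witnesses in $\mathbb F[t]$.*

The proof occupies the rest of this section.

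### 4.1. Two equations

Put
$$B=\{0,1\}^d,\qquad\alpha=(2,\dots,2),\qquad\beta=(3,\dots,3),\qquad B^+=B\cup\{\alpha,\beta\}.$$
For a $d$-tuple $T$, define the conditions
$$\operatorname{Cyc}(T;u):\qquad\exists(g_r)_{r\in B^+}\quad g_\beta=u,\quad\sum_{r\in B^+}t^rg_r^b=\sum_{r\in B^+}T^rg_r,$$
$$\operatorname{Add}(T;u,u'):\qquad\exists(g_r)_{r\in B}\quad\sum_{r\in B}t^rg_r^b+t^\alpha u'^{\,b}=u+\sum_{r\in B}T^rg_r.$$
For fixed $T$, these equations are additive in the remaining variables, so sums of solutions are solutions.

**Lemma 4.2.** *Let $T=t^{(n)}\in\mathcal T_b$ and $u,u'\in K$.*

*(a) If $\operatorname{Cyc}(T;u)$ holds in $K$, then $u^P\in k[t]$.*

*(b) If $\operatorname{Add}(T;u,u')$ holds in $K$ and $u^P\in k[t]$, then $u'^P\in k[t]$.*

*Proof.* (a) Put $f=\sum_{r\in B^+}t^{Pr}(g_r^P)^b$. Since $g_r^P\in F$ and $Pr\in D$, we have $f\in V_b$ and $\Lambda_{b,Pr}f=g_r^P$. Raising the equation to the power $P$ gives $f=\Gamma f$, where $E=\{Pr:r\in B^+\}$. By Proposition 3.2(ii), $f\in k[t]$. Hence $u^P=\Lambda_{b,P\beta}f\in k[t]$.

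(b) Put $f=\sum_{r\in B}t^{Pr}(g_r^P)^b+t^{P\alpha}(u'^P)^b\in V_b$, and take $E=\{Pr:r\in B\}$. Then $f-\Gamma f=u^P\in k[t]$. By Proposition 3.2(i), the element $u'^P=\Lambda_{b,P\alpha}f$ is integral.

Let $\sigma\in\operatorname{Gal}(F/L)$. It preserves $V_b$, commutes with $\Gamma$, and fixes $u^P$. So $\sigma f-f$ lies in $V_b$ and is fixed by $\Gamma$. Since $P\alpha\notin E$, Proposition 3.2(ii) gives
$$\sigma(u'^P)-u'^P=\Lambda_{b,P\alpha}(\sigma f-f)=0.$$
Thus $u'^P$ is an integral element of $L$, that is, a polynomial. ∎

### 4.2. Constructing solutions

The construction leading to (12) below works for every power $b>1$ of $p$. We will also use it with $b=p$ in §5.

Let $n=b^a$ and $T=t^{(n)}$. Every $J\in\mathbb N^d$ has a unique expansion $J=\sum_ib^ir_i$ with *digits* $r_i\in[b]$. Put
$$s(J)=r_0,\qquad\tau(J)=\frac{J-s(J)}b+n\,s(J).$$
On $[bn]$, the map $\tau$ rotates the $a+1$ digits cyclically.

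Given $J\in\mathbb N^d$, $c_0\in\mathbb F$ and $\ell\ge1$, put $J_i=\tau^i(J)$ and $c_i=c_0^{1/b^i}\in\mathbb F$. For $r\in[b]$ define
$$g_r=\sum_{\substack{0\le i<\ell\\ s(J_i)=r}}c_{i+1}\,t^{(J_i-r)/b}\in\mathbb F[t].\tag{11}$$
The term with index $i$ contributes $c_it^{J_i}$ to $t^rg_r^b$, and $c_{i+1}t^{J_{i+1}}$ to $T^rg_r$. Summing, we get the telescoping identity
$$\sum_{r\in[b]}\bigl(t^rg_r^b-T^rg_r\bigr)=c_0t^{J}-c_\ell t^{J_\ell}.\tag{12}$$

**Lemma 4.3.** *Let $T=t^{(n)}$ with $n=b^a$ and $a\geq1$, and let $c\in\mathbb F$.*

*(a) Suppose that $\mathbb F\subseteq\mathbb F_{bn}$ and that all digits of $j\in[n]$ lie in $B\cup\{\alpha\}$. Then $\operatorname{Cyc}(T;ct^j)$ holds with witnesses in $\mathbb F[t]$.*

*(b) Let $1\le\ell\le a$, and put $\lambda=b^{\ell+1}$ and $\nu=b^{a-\ell}$. Suppose that all digits of $w\in[b^\ell]$ lie in $B$, and let $z\in\mathbb N^d$ be arbitrary. Then*
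$$\operatorname{Add}\bigl(T;\ c^\lambda t^{\,w+b^\ell\alpha+\lambda z},\ c\,t^{\,z+\nu w}\bigr)$$
*holds with witnesses in $\mathbb F[t]$.*

*Proof.* (a) Use (11) with $J=\beta+bj$, $c_0=c^b$ and $\ell=a+1$. Then $J_\ell=J$ and $c_\ell=c_0$, so the right side of (12) vanishes. The values $s(J_i)$ for $0\le i\le a$ are the digits of $J$. They lie in $B^+$, and only the one with $i=0$ equals $\beta$. So $g_r=0$ for $r\notin B^+$, and $g_\beta=ct^j$.

(b) Use (11) with $J=w+b^\ell\alpha+\lambda z$ and $c_0=c^\lambda$. Write $w=\sum_{i<\ell}b^ir_i$ and $w_{<i}=\sum_{l<i}b^lr_l$. We claim that
$$J_i=\frac{w-w_{<i}}{b^i}+b^{\ell-i}\alpha+b^{\ell+1-i}(z+\nu w_{<i})\qquad(0\le i\le\ell).$$
This holds for $i=0$. If it holds for some $i<\ell$, then $s(J_i)=r_i$, and the formula for $i+1$ follows from $nr_i=b^{\ell-i}\nu\,b^ir_i$.

In particular $g_r=0$ for $r\notin B$. Also $J_\ell=\alpha+b(z+\nu w)$ and $c_\ell=c^b$, so $c_\ell t^{J_\ell}=t^\alpha(ct^{z+\nu w})^b$. Thus (12) is the required equation. ∎

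### 4.3. Proof of Proposition 4.1

Let $\Pi_0(x)$ assert that there are tuples $T^{\langle0\rangle},\dots,T^{\langle b-1\rangle}\in\mathcal T_b$ and elements $u_0,\dots,u_{b-1}$ such that
$$\operatorname{Cyc}(T^{\langle0\rangle};u_0),\qquad\operatorname{Add}(T^{\langle i\rangle};u_{i-1},u_i)\quad(1\le i\le b-1),\qquad u_{b-1}=x.$$
Here membership in $\mathcal T_b$ is expressed by Lemma 2.2. Since $b$ is fixed, this is a finite system. By Lemma 4.2 and induction on $i$, if $\Pi_0(x)$ holds in $K$, then $x^P\in k[t]$.

We show that every $x\in\mathbb F[t]$ satisfies $\Pi_0$ with witnesses in $\mathbb F[t]$. Choose $\ell\ge1$ such that all exponents of $x$ lie in $[b^\ell]$, and put $\lambda=b^{\ell+1}$. Choose a power $n_0\ge\lambda^{b-1}$ of $b$ with $\mathbb F\subseteq\mathbb F_{bn_0}$. Put
$$n_i=b^\ell\lambda^{b-1-i}\quad(1\le i\le b-1),\qquad T^{\langle i\rangle}=t^{(n_i)}\quad(0\le i\le b-1).$$
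These parameters depend only on $\ell$ and $\mathbb F$. By additivity, it therefore suffices to treat a single monomial $ct^j$, with $c\in\mathbb F$ and $j\in[b^\ell]$, using these parameters.

Every digit in $[b]$ is a sum of $b-1$ elements of $B$. So we can write $j=w_1+\dots+w_{b-1}$, where each $w_i\in[b^\ell]$ has all its digits in $B$. For $0\le i\le b-1$, put
$$e_i=\sum_{h=i+1}^{b-1}\lambda^{h-i-1}(w_h+b^\ell\alpha)+\lambda^{b-1-i}(w_1+\dots+w_i),\qquad u_i=c^{\lambda^{b-1-i}}t^{e_i}.$$

The exponent $e_0$ lies in $[\lambda^{b-1}]\subseteq[n_0]$, and its digits lie in $B\cup\{\alpha\}$. So $\operatorname{Cyc}(T^{\langle0\rangle};u_0)$ holds by Lemma 4.3(a).

For $1\le i\le b-1$, put $z_i=e_i-\lambda^{b-1-i}w_i\in\mathbb N^d$. Then
$$e_{i-1}=w_i+b^\ell\alpha+\lambda z_i,\qquad e_i=z_i+\lambda^{b-1-i}w_i.$$
So $\operatorname{Add}(T^{\langle i\rangle};u_{i-1},u_i)$ holds by Lemma 4.3(b). Finally $u_{b-1}=ct^j$, and all the witnesses lie in $\mathbb F[t]$.

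Now define
$$\Pi(x):\qquad\exists(x_r)_{r\in[P]}\quad x=\sum_{r\in[P]}t^rx_r^P\quad\text{and}\quad\Pi_0(x_r)\text{ for all }r.$$
Property (i) holds because each $x_r^P$ lies in $k[t]$. Property (ii) holds because $\mathbb F$ is perfect, so every $x\in\mathbb F[t]$ has such an expression with $x_r\in\mathbb F[t]$. ∎

## 5. Controlling degrees and coefficients

**Lemma 5.1.** *There is a condition $\operatorname{Deg}(x,T)$ such that, for every $T=t^{(Q)}\in\mathcal T_p$:*

*(i) if $\operatorname{Deg}(x,T)$ holds in $K$, then $x\in k[t]$ and all exponents of $x$ lie in $[Q]$;*

*(ii) if $x\in\mathbb F[t]$ has all its exponents in $[Q]$, then $\operatorname{Deg}(x,T)$ holds with witnesses in $\mathbb F[t]$.*

*Proof.* Apply Proposition 4.1 to the tuple $t^{-1}=(t_1^{-1},\dots,t_d^{-1})$, with the same field $k$. This gives a system $\Pi^-$ with coefficients in $\mathbb F_p[t^{-1}]$. A polynomial $x\in k[t]$ has all its exponents in $[Q]$ if and only if $x/\theta^{Q-1}\in k[t^{-1}]$. So we require
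$$\Pi(x)\quad\text{and}\quad\Pi^-\bigl(\theta x/(T_1\cdots T_d)\bigr).$$

To turn this into a condition, introduce a tuple $Z\in\mathcal T_p$, replace each quantified variable $y$ of $\Pi^-$ by $y/(Z_1\cdots Z_d)$, and clear denominators. The denominators are nonzero, so the meaning in $K$ is unchanged. This gives (i). For (ii), note that any finitely many elements of $\mathbb F[t^{-1}]$ lie in $\mathbb F[t]$ after multiplication by a large enough power of $\theta$. ∎

Put $\mathbf 1=(1,\dots,1)$. For $d$-tuples $T$ and $U$, let $\operatorname{Coef}(x,T,U)$ assert that there are elements $y$ and $g_r$ $(r\in[p])$, all satisfying $\Pi$, such that
$$\sum_{r\in[p]}t^rg_r^p=\sum_{r\in[p]}U^rg_r,\qquad g_{\mathbf 1}=x+T_1y.\tag{13}$$

**Lemma 5.2.** *Let $T=t^{(Q)}$ and $U=t^{(n)}$ lie in $\mathcal T_p$. Let $x\in K\cap k[t]$ have all its exponents in $[Q]$.*

*(i) If $\operatorname{Coef}(x,T,U)$ holds in $K$, then $x\in\mathbb F_{pn}[t]$.*

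*(ii) If $x\in\mathbb F[t]$, $\mathbb F\subseteq\mathbb F_{pn}$ and $n\ge Q^2$, then $\operatorname{Coef}(x,T,U)$ holds with witnesses in $\mathbb F[t]$.*

*Proof.* Write $n=p^a$ and $Q=p^m$. Use the notation of §4.2 in base $p$, with $U$ in place of $T$.

(i) By Proposition 4.1, $y$ and all $g_r$ lie in $k[t]$. Write $f=\sum_rt^rg_r^p=\sum_Jf_Jt^J$ with $f_J\in k$. The first equation of (13) says
$$\sum_Jf_Jt^J=\sum_Jf_J^{1/p}t^{\tau(J)}.$$
The map $\tau$ strictly decreases any coordinate that is at least $pn$, and it keeps any other coordinate below $pn$. Comparing degrees in each $t_i$ therefore shows that all exponents of $f$ lie in $[pn]$.

On $[pn]$, the map $\tau$ is a permutation with $\tau^{a+1}=\mathrm{id}$. So $f_{\tau(J)}=f_J^{1/p}$, and hence $f_J^{pn}=f_J$. It follows that $g_{\mathbf 1}\in\mathbb F_{pn}[t]$. By the second equation of (13), $x$ is the sum of the terms of $g_{\mathbf 1}$ of $t_1$-degree less than $Q$. So $x\in\mathbb F_{pn}[t]$.

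(ii) By Proposition 4.1(ii), it suffices to solve (13) in $\mathbb F[t]$. By additivity we may assume $x=ct^j$ with $j\in[Q]$. Use (11) with $J=\mathbf 1+pj$, $c_0=c^p$ and $\ell=a+1$. By (12), the first equation of (13) holds.

The index $i=0$ contributes $ct^j$ to $g_{\mathbf 1}$. For $m<i\le a$ we have $s(J_i)=0$, so these indices contribute nothing to $g_{\mathbf 1}$. For $1\le i\le m$, the exponent $J_i$ has the digit $\mathbf 1$ in position $a+1-i\ge m+1$, so any contribution of $i$ is divisible by $t_1^Q$. Hence $g_{\mathbf 1}-x\in T_1\mathbb F[t]$. ∎

**Proposition 5.3.** *The set $A$ is strongly Diophantine for $(A,K)$. If $K$ contains $\Omega=\overline{\mathbb F}_p$, then $\Omega[t]$ is Diophantine over $K$.*

*Proof.* Write $U^p=(U_1^p,\dots,U_d^p)$ and consider the condition
$$\exists\,T,U\in\mathcal T_p:\quad\operatorname{Deg}(x,T),\quad\operatorname{Coef}(x,T,U),\quad\operatorname{Coef}(x,T,U^p).$$
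Suppose it holds in $K$, with $U=t^{(n)}$. By Lemmas 5.1(i) and 5.2(i), $x$ is a polynomial with coefficients in $\mathbb F_{pn}\cap\mathbb F_{p^2n}=\mathbb F_p$. Conversely, given $x\in A$, choose $Q$ large and $n\ge Q^2$. Parts (ii) of the same lemmas, together with Lemma 2.2, provide witnesses in $A$.

If we omit the last clause, the condition still implies $x\in\Omega[t]$. If $\Omega\subseteq K$, every $x\in\Omega[t]$ satisfies this shorter condition: choose $Q$ large, and then choose $n\ge Q^2$ such that $\mathbb F_{pn}$ contains the coefficients of $x$. ∎

Proposition 5.3 with $d=1$ already reduces Hilbert's Tenth Problem over $\mathbb F_p[t]$, which Denef [Den] proved undecidable, to the problem over $K$.

## 6. Proofs of the main theorems

### Proof of Theorem 1

Let $X\subseteq A^m$ be listable. If $d=1$, Theorem D gives a system defining $X$ over $A$. Use Proposition 5.3 to require that every variable of this system lie in $A$. The resulting system shows that $X$ is strongly Diophantine.

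Now let $d\geq 2$. For a power $Q>1$ of $p$, let $\chi_Q:A\to\mathbb F_p[t_1]$ be the homomorphism with $t_i\mapsto t_1^{Q^{i-1}}$. It is the identity on $\mathbb F_p[t_1]$, and its kernel is generated by the elements $t_i-t_1^{Q^{i-1}}$ for $2\le i\le d$. It is injective on polynomials with exponents in $[Q]$.

Let $X^*$ be the set of all tuples
$$\bigl(t_1^Q,t_1^{Q^2},\dots,t_1^{Q^{d-1}};\ \chi_Q(x_1),\dots,\chi_Q(x_m)\bigr),$$
where $Q>1$ is a power of $p$ and $x\in X$ has all its exponents in $[Q]$. This is a listable set of tuples from $\mathbb F_p[t_1]$. By the case $d=1$, it is strongly Diophantine for $(\mathbb F_p[t_1],K)$, and hence for $(A,K)$.

Consider the following condition on $x$. There exist $(z;y)\in X^*$, a tuple $T\in\mathcal T_p$ with $T_1=z_1$, and elements $h_{il}\in A$, such that for every $l$,
$$x_l\in A,\qquad\operatorname{Deg}(x_l,T),\qquad x_l-y_l=\sum_{i=2}^d(t_i-z_{i-1})h_{il}.$$
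Every $x\in X$ satisfies this with witnesses in $A$.

Conversely, suppose it holds in $K$, with $T=t^{(Q)}$. Then $x\in A^m$ has its exponents in $[Q]$. Moreover $\chi_Q(x)=y=\chi_Q(x')$ for some $x'\in X$ with exponents in $[Q]$. By injectivity, $x=x'\in X$. ∎

### Proof of Theorem 2

Let $H\subseteq\mathbb N$ be listable and undecidable. By Theorem 1 with $d=1$, there is a system $S(x,y)$ over $\mathbb F_p[t]$ such that $S(t^n,y)$ is solvable in $R$ exactly when $n\in H$.

Choose $e\geq2$ such that $t$ is not an $e$-th power in $K$. In the notation of Lemma 2.1, any $e>h(t)$ works. For $f,g\in K$, the equation $f^e-tg^e=0$ is equivalent to $f=g=0$. Using this repeatedly, replace $S$ by a single polynomial $G(x,y)$ over $\mathbb F_p[t]$. An algorithm that decides whether $G(t^n,y)$ has a zero in $R$ would decide $H$. ∎

### Proof of Theorem 3

Diophantine sets over a computable ring are listable. For the converse, let $K$ be the fraction field of $R$. Since $R$ is infinite, $K$ is a function field over $\mathbb F_p$. Choose a transcendence basis $t$ contained in $R$, and a basis $\omega_1,\dots,\omega_s\in R$ of $K$ over $\mathbb F_p(t)$.

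If $X\subseteq R^m$ is listable, then so is
$$Y=\Bigl\{(a_0,(a_{il}))\in A^{1+sm}:\ a_0\ne0,\ \Bigl(a_0^{-1}\sum_ia_{il}\omega_i\Bigr)_{1\le l\le m}\in X\Bigr\}.\tag{14}$$
By Theorem 1, $Y$ is Diophantine over $R$. A tuple $x\in R^m$ lies in $X$ if and only if some element of $Y$ satisfies $a_0x_l=\sum_ia_{il}\omega_i$ for all $l$. ∎

### Proof of Theorem 4

A Diophantine set is listable. It is stable under $\operatorname{Gal}(K/K_0)$ as soon as $K_0$ contains the coefficients of its definition.

Conversely, let $X$ and $K_0$ be as in the statement. Choose a transcendence basis $t$ of $K_0/\mathbb F_p$. It is also a transcendence basis of $K/\Omega$. By Proposition 5.3, the sets $\Omega[t]$ and $\Omega[t^{-1}]$ are Diophantine over $K$, and so is their intersection $\Omega$.

**Claim.** *Let $Y\subseteq\Omega[t]^e$ be listable and stable under $\operatorname{Gal}(\Omega/\mathbb F_q)$, acting on coefficients, for some power $q>1$ of $p$. Then $Y$ is Diophantine over $K$.*

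We first reduce to $q=p$. Write $\mathbb F_q=\mathbb F_p(\xi)$, and let $Y'$ be the union of the $\operatorname{Gal}(\Omega/\mathbb F_p)$-conjugates of $\{\xi\}\times Y$. Then $Y'$ is listable and stable under $\operatorname{Gal}(\Omega/\mathbb F_p)$, and $Y=\{y:(\xi,y)\in Y'\}$. So assume $q=p$.

Let $Y^\dagger$ be the set of triples $(T,g,G)$, where $T=t^{(Q)}\in\mathcal T_p$, $g\in\mathbb F_p[t_1]$ is irreducible and $G\in A^e$, with the following property: for some root $\zeta$ of $g$, the tuple of remainders of the $G_l$ on division by $t_1^Q-\zeta$ lies in $Y$. The tuples obtained from different roots are conjugate, so the property then holds for every root. The set $Y^\dagger$ is listable, hence Diophantine over $K$ by Theorem 1.

We show that $y\in Y$ if and only if there are $(T,g,G)\in Y^\dagger$ and $\zeta\in\Omega$ such that $g\in(t_1-\zeta)\Omega[t]$ and, for all $l$,
$$\operatorname{Deg}(y_l,T),\qquad G_l-y_l\in(T_1-\zeta)\Omega[t].$$
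These requirements imply that $\zeta$ is a root of $g$ and that $y$ is the corresponding tuple of remainders. So they imply $y\in Y$.

Conversely, let $y\in Y$. Choose $\zeta$ generating a finite field that contains the coefficients of $y$, and let $g$ be its minimal polynomial. Choose $Q$ such that all exponents of $y$ lie in $[Q]$. Write $y_l=\sum_i\zeta^iy_{li}$ with $y_{li}\in A$, and put $G_l=\sum_it_1^{Qi}y_{li}$. All the requirements then hold. They are Diophantine, so the claim follows.

Now let $\omega_1,\dots,\omega_s$ be a basis of $K_0$ over $\mathbb F_p(t)$. It spans $K$ over $\Omega(t)$. Define $Y$ by (14), with $\Omega[t]$ in place of $A$. This set is listable and stable under $\operatorname{Gal}(K/K_0)$. That group fixes $t$ and maps onto $\operatorname{Gal}(\Omega/\Omega\cap K_0)$, and $\Omega\cap K_0$ is finite. By the claim, $Y$ is Diophantine. As in the proof of Theorem 3, it follows that $X$ is Diophantine.

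It remains to check the examples. Every subfield of $K$ containing $\Omega$ is finitely generated over $\Omega$. In transcendence degree $1$, every valuation ring other than $K$ is the localization of some subalgebra $\Omega[x_1,\dots,x_s]$ at the maximal ideal $(x_1,\dots,x_s)$. So each set in the last assertion of the theorem is listable, and it is stable under $\operatorname{Gal}(K/K_0)$ once $K_0$ contains the finitely many generators involved. ∎
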